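\documentclass[12pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\oG}{\overline\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}

\title{Cocycle Superrigidity without Property $(T)$:\\ Congruence Actions of Complex Hyperbolic Lattices}
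\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ioana proved that the profinite actions of Kazhdan groups are virtually cocycle superrigid for all countable targets. The known extensions of his theorem use either relative property $(T)$ or a product structure. We prove that its conclusion holds for the congruence completions of cocompact arithmetic lattices in $\SU(2,1)$, and of cocompact arithmetic lattices of the first type in $\SU(n,1)$ for every $n\geq2$. These groups are hyperbolic and have the Haagerup property. It follows that their congruence actions are virtually $W^*$-superrigid.

The proof gives a criterion for any tower of normal covers in real rank one: it suffices that the first Laplace eigenvalues stay uniformly above $Q-1$, where $Q>2$ is the volume entropy. The threshold is sharp, and the conclusion fails for the congruence completions of Millson's real hyperbolic lattices. We also obtain a linear cosystolic inequality, with arbitrary countable coefficient groups, for congruence ball quotients.
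\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Rigidity from a spectral gap}

Many cocycle superrigidity theorems are proved in two steps. One first deforms the cocycle slightly, using a symmetry of the action. One then shows that two nearby cocycles are cohomologous, and integrates this information along the deformation. Popa introduced the method for Bernoulli shifts \cite{Po1,Po2}. Ioana \cite{Io1} found its counterpart for profinite actions, where the deformation is right translation by a small open subgroup.

To state his theorem, let $\Gamma$ be a finitely generated group and let $(\Gamma_i)$ be a decreasing sequence of normal subgroups of finite index. The group $\Gamma$ acts by left translation on
\[
 \oG:=\varprojlim\Gamma/\Gamma_i ,
\]
preserving Haar measure. We call this action \emph{virtually cocycle superrigid} if every measurable cocycle $\Gamma\times\oG\to\Delta$, with values in any countable group $\Delta$, is cohomologous to one that factors through $\Gamma\times\Gamma/\Gamma_i$ for some $i$. Such a cocycle is determined, up to cohomology, by a homomorphism $\Gamma_i\to\Delta$. Ioana's theorem says that this holds whenever $\Gamma$ has property $(T)$, and more generally when $\Gamma$ has an infinite normal subgroup with relative property $(T)$ that acts ergodically.

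All the rigidity enters in the second step. Gaboriau--Ioana--Tucker-Drob \cite{GIT} carried out that step for left-right translation actions of product groups, and Drimbe--Ioana--Peterson \cite{DIP} did so for irreducible lattices in products. For general profinite actions with spectral gap, Ioana \cite{Io2} proved rigidity for homomorphisms between two such orbit relations, which concerns a restricted class of cocycles.

These results leave open the basic case of real rank one: \emph{can a lattice in $\SO(n,1)$ or $\SU(n,1)$ have a free profinite action that is virtually cocycle superrigid?} Both of the known mechanisms are unavailable. The lattices have the Haagerup property \cite{FH}, so no infinite subgroup has relative property $(T)$, and the ambient group has no product structure. The question is also natural for von Neumann algebras. Ozawa and Popa \cite{OP} proved uniqueness of the Cartan subalgebra for exactly these profinite actions, but their hypotheses exclude those of Ioana's theorem.

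We answer the question affirmatively. The second step can be carried out with a spectral gap alone, provided that the gap exceeds an explicit geometric threshold. Congruence quotients of the complex ball lie above that threshold.

\subsection{Cocycle superrigidity for congruence actions}

Let $\bG$ be a simply connected, almost $\QQ$-simple, $\QQ$-anisotropic group such that $\bG(\RR)$ is the product of $\SU(n,1)$ and a compact group. We say that $\bG$ is of the \emph{first type} if it is obtained by restriction of scalars from the special unitary group of a Hermitian form in $n+1$ variables over a CM field. An example is the form $|z_1|^2+\dots+|z_n|^2-\sqrt2\,|z_0|^2$ over $\QQ(\sqrt2,\sqrt{-1})$. A torsion-free congruence subgroup of $\bG(\QQ)$ embeds as a cocompact lattice in $\mathrm{PU}(n,1)$.

\begin{theoremalpha}\label{thm:A}
Let $\bG$ be as above. Suppose that $n=2$, or that $n\geq3$ and $\bG$ is of the first type. Let $\Gamma<\bG(\QQ)$ be a torsion-free congruence subgroup, and let $(\Gamma_i)$ be any decreasing sequence of congruence subgroups that are normal in $\Gamma$. Then the action $\Gamma\curvearrowright\oG$ is virtually cocycle superrigid.
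\end{theoremalpha}

The theorem covers the full congruence completion, and also the closure of $\Gamma$ at a single prime. To our knowledge these are the first virtually cocycle superrigid free profinite actions of non-elementary hyperbolic groups without property $(T)$. It is not a vanishing theorem: lattices of the first type have congruence subgroups with positive first Betti number \cite{Ka}.

\subsubsection{Orbit equivalence and von Neumann algebras}

\begin{corollary}\label{cor:W}
In Theorem~\ref{thm:A}, assume that $\bigcap_i\Gamma_i=\{1\}$. Let $\Lambda\curvearrowright Y$ be any free ergodic probability-preserving action of a countable group. Suppose that it is orbit equivalent to $\Gamma\curvearrowright\oG$, or just that
\[
 L^\infty(Y)\rtimes\Lambda\cong L^\infty(\oG)\rtimes\Gamma .
\]
Then there are $i$ and a subgroup $\Lambda_0\leq\Lambda$ of index $[\Gamma:\Gamma_i]$ such that $\Lambda\curvearrowright Y$ is induced from an action of $\Lambda_0$ that is conjugate to $\Gamma_i\curvearrowright\oG_i$. Here $\oG_i$ is the closure of $\Gamma_i$ in $\oG$.
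\end{corollary}

For hyperbolic groups with property $(T)$, such as cocompact lattices in $\mathrm{Sp}(n,1)$, virtual $W^*$-superrigidity of profinite actions was obtained by Chifan and Sinclair \cite{CS} from Ioana's theorem.

\subsubsection{A cosystolic inequality}

Our argument is uniform over the tower, so it also gives information at each finite level.

\begin{corollary}\label{cor:cosys}
Let $\Gamma$ be as in Theorem~\ref{thm:A}, with a finite generating set $S$. There is $c>0$ with the following property. For every congruence subgroup $\Gamma'\leq\Gamma$, every countable group $\Delta$, and every cocycle $w:\Gamma\times\Gamma/\Gamma'\to\Delta$ that is not a coboundary,
\[
 \#\{(s,x)\in S\times\Gamma/\Gamma':w(s,x)\neq1\}\geq c\,[\Gamma:\Gamma'] .
\]
\end{corollary}

For instance, a hypersurface representing a nonzero codimension-one homology class modulo $2$ in a congruence ball quotient must cross a fixed proportion of the edges of the Schreier graph. Inequalities of this kind, with nonabelian coefficients, go by the name of cosystolic expansion; see \cite{DM}.

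\subsubsection{Sharpness}

Real hyperbolic lattices behave differently. Let $q$ be an anisotropic quadratic form in $n+1$ variables over a totally real field $F$, of signature $(n,1)$ at one place and definite at the others. We call a torsion-free congruence subgroup $\Gamma<\SO(q)$, contained in $\SO_0(n,1)$, a \emph{Millson lattice} if, for some $e\in F^{n+1}$, the hyperplane $e^\perp$ projects to an embedded, two-sided, nonseparating closed hypersurface in $\Gamma\backslash\HH^n_\RR$. Millson \cite{Mi} constructed such lattices in every dimension.

\begin{theoremalpha}\label{thm:B}
The action of a Millson lattice on its full congruence completion is not virtually cocycle superrigid.
\end{theoremalpha}

These actions have spectral gap \cite{BS}. Thus the size of the gap matters, and the next result says how large it must be.

\subsection{A spectral criterion}

Let $G$ be a connected centre-free simple Lie group of real rank one, with symmetric space $X$. We scale the metric so that the largest sectional curvature is $-1$, and write $Q$ for the volume entropy. Thus $Q=n-1$ for $\HH^n_\RR$ and $Q=2n$ for $\HH^n_\CC$, $n\geq2$. For a lattice $\Gamma<G$, let $\lambda_1(\Gamma\backslash X)$ be the bottom of the Laplace spectrum on the orthogonal complement of the constants.

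\begin{theoremalpha}\label{thm:C}
Assume that $Q>2$. Let $\Gamma<G$ be a lattice, and let $(\Gamma_i)$ be a decreasing sequence of normal subgroups of finite index. If
\begin{equation}\label{eq:threshold}
 \inf_i\lambda_1(\Gamma_i\backslash X)>Q-1,
\end{equation}
then $\Gamma\curvearrowright\oG$ is virtually cocycle superrigid.
\end{theoremalpha}

Theorem~\ref{thm:A} follows from this criterion and from the bound $\lambda_1\geq84/25>3$ of Bergeron and Clozel \cite{BC} for congruence quotients of $\HH^2_\CC$. The same authors proved, using Arthur's classification, that the congruence covers in Theorem~\ref{thm:B} satisfy $\lambda_1\geq n-2=Q-1$ when $n\geq4$ \cite{BC2}. So the strict inequality in \eqref{eq:threshold} cannot be weakened. We do not use this last result in any proof.

\subsection{Method}

Comparing two nearby cocycles amounts to finding an invariant section of a bundle with countable fibres, given a section that is invariant outside a set of small measure $\eps$. Under property $(T)$ one does this by projecting onto the invariant vectors of a unitary representation built from the cocycles. That representation is uncontrolled in our setting. We use only the representation on $L^2$ of the base space, and correct the section by hand.

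At each point, transport back the values that the section takes near a sphere of radius $t$ in the orbit, and take a majority vote. The vote is decisive if most pairs of points near the sphere can be joined by a path that avoids the bad set. In every rank-one space, two points of the sphere are joined within it by a path of length $O(e^t)$. It therefore suffices that the bad set occupy a small multiple of $e^{-t}$ of the sphere. If spherical averages have norm $O(e^{-\kappa t})$ on functions of mean zero, Chebyshev's inequality shows that this fails on a set of measure
\[
 O\big(e^{2t}e^{-2\kappa t}\,\eps\big).
\]
When $\kappa>1$ and $t$ is large, the new section has at most half the defect of the old one, and we iterate. Condition \eqref{eq:threshold} gives precisely $\kappa>1$. A hyperplane in $\HH^n_\RR$ disconnects the sphere while its unit neighbourhood occupies only about $e^{-t}$ of it, which explains Theorem~\ref{thm:B}.

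Correction by majority is a standard device in property testing \cite{BLR}. Shalom \cite{Sh} used decay of matrix coefficients in rank one as a substitute for property $(T)$ in the study of linear cocycles. The passage from nearby cocycles to superrigidity is due to Ioana \cite{Io1}; we follow the form given in \cite{Fu,Io2} and include the proof.

\subsection{Outlook}

The restrictions in Theorem~\ref{thm:A} come only from the eigenvalue bounds that we quote. Theorem~\ref{thm:C} applies to non-uniform lattices, and to the other arithmetic lattices in $\SU(n,1)$, whenever \eqref{eq:threshold} is available. We do not know whether a lattice in $\SO(n,1)$ can have a virtually cocycle superrigid free profinite action. For $n\geq4$ it would suffice to find a residual tower of normal covers satisfying \eqref{eq:threshold}.

\subsection{Structure of the paper}

Section~\ref{sec:def} sets up notation and states the stability theorem on which the positive results rest. Section~\ref{sec:structure} proves it from two lemmas, which occupy Sections~\ref{sec:exist} and~\ref{sec:agree}. Section~\ref{sec:cons} deduces the results of the introduction. The geometric and spectral estimates are collected in Appendices~\ref{app:geom} and~\ref{app:spec}.

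\section{Definitions and notation}\label{sec:def}

\subsection{Geometric notation}

We keep $G$, $X$ and $Q$ as above. Fix $o\in X$, with stabiliser $K$. Let $m_G$ be a Haar measure on $G$, which is bi-invariant, and let $m_K$ be the Haar probability on $K$. Put
\[
 |g|:=d(o,go),\qquad G_r:=\{g:|g|\leq r\},\qquad A_t:=\{g:t\leq|g|\leq t+1\}.
\]
The function $|\cdot|$ is symmetric, subadditive and $K$-bi-invariant, and
\begin{equation}\label{eq:dist}
 |g_1g_2^{-1}|=d(g_1^{-1}o,g_2^{-1}o).
\end{equation}
Let $(a_t)$ be the group of transvections along a unit-speed geodesic through $o$. Then $\{g:|g|=t\}=Ka_tK$, and hence $G_{r+s}=G_rG_s$. We write
\[
 \sigma_t:=m_K*\delta_{a_t}*m_K,
\]
and let $\nu_t$ be the normalised restriction of $m_G$ to $A_t$. The measure $\nu_t$ is an average of the $\sigma_s$ with $t\leq s\leq t+1$.

\subsection{Cocycles and sections}

Let $H$ be $G$ or a lattice in $G$. An \emph{$H$-space} is a standard Borel space $Y$ with a Borel action of $H$ and an invariant probability $m$. A \emph{cocycle} with values in a countable group $\Delta$ is a Borel map $\alpha:H\times Y\to\Delta$ with
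\[
 \alpha(gh,y)=\alpha(g,hy)\,\alpha(h,y).
\]
We require the identity to hold everywhere. For a lattice this is arranged by discarding an invariant null set, and the cocycles of $G$ in our applications are induced from lattices. Two cocycles $\alpha,\alpha'$ are \emph{cohomologous} if there is a measurable $\psi:Y\to\Delta$ such that, for each $g$, one has $\alpha'(g,y)=\psi(gy)^{-1}\alpha(g,y)\psi(y)$ almost everywhere.

\begin{definition}[Sections and their defect]
Let $Z$ be a countable set on which $\Delta$ acts. A \emph{section} is a Borel map $u:Y\to Z$. Its \emph{defect} at $g\in H$ is
\[
 d_u(g):=m\{y:u(gy)\neq\alpha(g,y)u(y)\}.
\]
The section is \emph{invariant} if $d_u\equiv0$. When $H=G$, we put $\eps(u):=\sup_{g\in G_3}d_u(g)$.
\end{definition}

Invariance of $m$ gives, for sections $u$ and $v$,
\begin{equation}\label{eq:defect}
 d_u(gh)\leq d_u(g)+d_u(h),\qquad d_v(g)\leq d_u(g)+2m\{u\neq v\}.
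\end{equation}

\subsection{Decay of spherical averages}

For a $G$-space $Y$ and a probability $\theta$ on $G$, put $P_\theta f(y):=\int f(gy)\,d\theta(g)$.

\begin{definition}[Decay]
The $G$-space $Y$ has \emph{decay $(\kappa,C_0)$} if
\[
 \|P_{\sigma_t}f\|_2\leq C_0e^{-\kappa t}\|f\|_2
\]
for every $t\geq0$ and every $f\in L^2(Y)$ of mean zero.
\end{definition}

This condition involves only the $K$-invariant functions on $Y$. It is compatible with the presence of first cohomology, which is carried by other $K$-types.

\subsection{Statement of the main theorem}

\begin{theorem}[Stability of invariant sections]\label{thm:main}
Let $\kappa>1$ and $C_0>0$. There are $\eps_0>0$ and $C>0$, depending only on $G$, $\kappa$ and $C_0$, with the following property. Let $Y$ be a $G$-space with decay $(\kappa,C_0)$, let $\alpha:G\times Y\to\Delta$ be a cocycle, and let $Z$ be a countable $\Delta$-set. If $u:Y\to Z$ is a section with $\eps(u)\leq\eps_0$, then there is an invariant section $v$ with
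\[
 m\{u\neq v\}\leq C\eps(u).
\]
\end{theorem}

\section{The structure of almost invariant sections}\label{sec:structure}

Throughout Sections~\ref{sec:structure}--\ref{sec:agree}, the data $Y,\alpha,Z$ are as in Theorem~\ref{thm:main}.

\subsection{Preliminaries on majority values}

Given a section $u$ and $y\in Y$, define
\[
 \Phi_y:G\to Z,\qquad\Phi_y(g):=\alpha(g,y)^{-1}u(gy).
\]
The cocycle identity gives two formulas:
\begin{align}
 \Phi_y(hg)\neq\Phi_y(g)&\iff u(hgy)\neq\alpha(h,gy)u(gy),\label{eq:left}\\
 \Phi_{hy}(g)&=\alpha(h,y)\,\Phi_y(gh).\label{eq:right}
\end{align}

\begin{definition}[Majority value]
Let $t\geq1$. An element $z\in Z$ is the \emph{$t$-majority value} of $u$ at $y$ if $\nu_t\{g:\Phi_y(g)=z\}\geq3/4$. We write $E_t(u)$ for the Borel set of points at which there is no such value.
\end{definition}

\subsection{Statements of the key lemmas}

\begin{lemma}[Existence of majority values]\label{lem:exist}
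There is $c>0$, depending only on $G$, such that if $t\geq1$ and $\eps(u)\leq ce^{-t}$, then
\[
 m(E_t(u))\leq(C_0/c)^2\,e^{-2(\kappa-1)t}\,\eps(u).
\]
\end{lemma}

\begin{lemma}[Agreement of majority values]\label{lem:agree}
There is $\delta>0$, depending only on $G$, with the following property. Let $t\geq1$ and $h\in G_\delta$. If $u$ has $t$-majority values $z$ at $y$ and $z'$ at $hy$, then $z'=\alpha(h,y)z$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Since $\kappa>1$, we can fix $t\geq1$ with
\begin{equation}\label{eq:choose}
 2\lceil3/\delta\rceil\,(C_0/c)^2\,e^{-2(\kappa-1)t}\leq\tfrac12 .
\end{equation}
Put $\eps_0:=ce^{-t}$. Given $u$ with $\eps(u)\leq\eps_0$, let $u'(y)$ be the $t$-majority value of $u$ at $y$ when it exists, and let $u'(y):=u(y)$ otherwise.

By Lemma~\ref{lem:agree}, $d_{u'}(h)\leq2m(E_t(u))$ for $h\in G_\delta$. Every element of $G_3$ is a product of $\lceil3/\delta\rceil$ elements of $G_\delta$. Hence \eqref{eq:defect}, Lemma~\ref{lem:exist} and \eqref{eq:choose} give
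\[
 \eps(u')\leq\tfrac12\eps(u).
\]
If $u'(y)\neq u(y)$, then $\Phi_y(g)\neq u(y)$ on a set of $\nu_t$-measure at least $3/4$. By Fubini's theorem and \eqref{eq:defect},
\[
 m\{u'\neq u\}\leq\frac43\int d_u(g)\,d\nu_t(g)\leq\frac43\Big\lceil\frac{t+1}3\Big\rceil\eps(u)\leq2(t+1)\eps(u).
\]

Now put $u_0:=u$ and $u_{j+1}:=u_j'$. Then
\[
 \eps(u_j)\leq2^{-j}\eps(u),\qquad m\{u_{j+1}\neq u_j\}\leq2(t+1)2^{-j}\eps(u).
\]
By the Borel--Cantelli lemma, $u_j(y)$ is eventually constant for almost every $y$. The limit $v$ satisfies $m\{v\neq u\}\leq4(t+1)\eps(u)$. The second inequality in \eqref{eq:defect} shows that $d_v$ vanishes on $G_3$, and the first then shows that it vanishes on $G$.
\end{proof}

\section{Existence of majority values}\label{sec:exist}

We prove Lemma~\ref{lem:exist}. The local density of defects is measured by
\[
 b(y):=\frac{m_G\{h\in G_3:u(hy)\neq\alpha(h,y)u(y)\}}{m_G(G_3)} .
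\]
It satisfies $0\leq b\leq1$ and $\int b\,dm\leq\eps(u)$. Put $C_1:=m_G(G_3)/m_G(G_1)$, and let $\theta_1$ be the normalised restriction of $m_G$ to $G_1$.

\begin{claim}[One random step]\label{cl:step}
Let $y\in Y$, $x\in G$ and $\omega\in G_2$. If $\xi$ has law $\theta_1$, then
\[
 \mathbb P\big(\Phi_y(\xi\omega x)\neq\Phi_y(x)\big)\leq C_1\,b(xy).
\]
\end{claim}

\begin{proof}
The element $\xi\omega$ is uniformly distributed on $G_1\omega\subseteq G_3$. Apply \eqref{eq:left}.
\end{proof}

Fix $t\geq1$ and put $N:=\lceil2\pi\sinh t\rceil$, so that $N+2\leq7e^t$. Define the Markov operator
\[
 T:=\frac{2P_{\nu_t}+N\,P_{\sigma_t}P_{\theta_1}}{N+2}.
\]
It preserves integrals, and its norm on functions of mean zero is at most $C_0e^{-\kappa t}$.

\begin{claim}[A random path around the sphere]\label{cl:path}
For every $y\in Y$,
\[
 (\nu_t\otimes\nu_t)\{(g,g'):\Phi_y(g)\neq\Phi_y(g')\}\leq7C_1e^t\,Tb(y).
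\]
\end{claim}

\begin{proof}
Let $g,g'\in A_t$. The points $g^{-1}o$ and $g'^{-1}o$ are within distance $1$ of the sphere of radius $t$ about $o$. By Lemma~\ref{lem:sphere} and \eqref{eq:dist}, there are $c_0,\dots,c_N\in Ka_tK$ such that
\[
 c_0g^{-1}\in G_1,\qquad c_{j+1}c_j^{-1}\in G_1\quad(0\leq j<N),\qquad c_Ng'^{-1}\in G_1 .
\]
The admissible tuples form a nonempty compact set, and the conditions are closed in all the variables. So we may choose the $c_j$ as Borel functions of $(g,g')$.

Let $g,g',k,\xi_0,\dots,\xi_N$ be independent, where $g,g'$ have law $\nu_t$, the element $k$ has law $m_K$, and each $\xi_j$ has law $\theta_1$. Put $x_j:=\xi_jc_jk$, and consider the path
\[
 gk,\quad x_0,\quad x_1,\quad\dots,\quad x_N,\quad g'k .
\]
Its pair of endpoints has law $\nu_t\otimes\nu_t$. Each $x_j$ has law $\theta_1*\sigma_t$, because $c_j\in Ka_tK$ and $\theta_1$ is right $K$-invariant. Hence
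\[
 \mathbb E\,b(gky)=\mathbb E\,b(g'ky)=P_{\nu_t}b(y),\qquad\mathbb E\,b(x_jy)=P_{\sigma_t}P_{\theta_1}b(y).
\]
The $N+2$ steps of the path can be written as
\[
 x_0=\xi_0(c_0g^{-1})\,gk,\qquad x_{j+1}=\xi_{j+1}(c_{j+1}c_j^{-1}\xi_j^{-1})\,x_j,\qquad x_N=\xi_N(c_Ng'^{-1})\,g'k .
\]
In each formula the bracketed element lies in $G_2$, and the leftmost factor is independent of the remaining factors. Apply Claim~\ref{cl:step} conditionally to each step and sum. The probability that $\Phi_y$ changes somewhere along the path is at most $C_1(N+2)\,Tb(y)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exist}]
Put $c:=(56C_1)^{-1}$. Let $y\in E_t(u)$, and write $p_z:=\nu_t\{\Phi_y=z\}$. Then $\sum_zp_z^2\leq\max_zp_z<3/4$, so the left side in Claim~\ref{cl:path} exceeds $1/4$. It follows that $Tb(y)>2ce^{-t}$.

Let $\bar b:=\int b\,dm$. Since $\bar b\leq\eps(u)\leq ce^{-t}$, we have $T(b-\bar b)>ce^{-t}$ on $E_t(u)$. Chebyshev's inequality gives
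\[
 m(E_t(u))\leq c^{-2}e^{2t}\|T(b-\bar b)\|_2^2\leq(C_0/c)^2e^{-2(\kappa-1)t}\|b-\bar b\|_2^2 .
\]
Finally, $\|b-\bar b\|_2^2\leq\int b^2\,dm\leq\bar b\leq\eps(u)$.
\end{proof}

\section{Agreement of majority values}\label{sec:agree}

\begin{proof}[Proof of Lemma~\ref{lem:agree}]
Take $\delta$ from Lemma~\ref{lem:annulus}. The function $\Phi_y$ equals $z$ on a subset of $A_t$ of Haar measure at least $\frac34m_G(A_t)$. By \eqref{eq:right}, it equals $\alpha(h,y)^{-1}z'$ on a subset of $A_th$ with the same lower bound on its measure. Since $m_G(A_t\cup A_th)<\frac32m_G(A_t)$, the two subsets meet.
\end{proof}

\section{Deriving the consequences}\label{sec:cons}

\subsection{Stability for lattices}

Let $\Gamma<G$ be a lattice. Fix a Borel section $s:G/\Gamma\to G$ of the quotient map, and define $\beta:G\times G/\Gamma\to\Gamma$ by $g\,s(p)=s(gp)\beta(g,p)$. A $\Gamma$-space $\Omega$ induces the $G$-space $G/\Gamma\times\Omega$, with action $g(p,x)=(gp,\beta(g,p)x)$.

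\begin{proposition}\label{prop:lattice}
Let $\kappa>1$, $C_0>0$ and $\eta>0$. There are a finite set $F\subset\Gamma$ and $\eps>0$ with the following property. Let $\Omega$ be a $\Gamma$-space whose induced $G$-space has decay $(\kappa,C_0)$, let $w:\Gamma\times\Omega\to\Delta$ be a cocycle, and let $Z$ be a countable $\Delta$-set. If a section $u:\Omega\to Z$ satisfies $d_u(\gamma)\leq\eps$ for all $\gamma\in F$, then it agrees with an invariant section outside a set of measure at most $\eta$.
\end{proposition}

\begin{proof}
Put $\eps:=\frac13\min\{\eps_0,\eta/C\}$, with the constants of Theorem~\ref{thm:main}. Choose a compact set $L\subset G$ that contains $s(p)$ for all $p$ outside a set of measure $\eps$, and put $F:=\Gamma\cap L^{-1}G_3L$. For each $g\in G_3$, we have $\beta(g,p)\in F$ outside a set of measure $2\eps$.

Consider the cocycle $\alpha(g,(p,x)):=w(\beta(g,p),x)$ and the section $\tilde u(p,x):=u(x)$. Then
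\[
 d_{\tilde u}(g)=\int_{G/\Gamma}d_u(\beta(g,p))\,dp\leq3\eps\qquad(g\in G_3).
\]
Theorem~\ref{thm:main} gives an invariant section $\tilde v$ with $m\{\tilde v\neq\tilde u\}\leq\eta$.

Define $V:G\times\Omega\to Z$ by $V(s(p)\gamma,x):=w(\gamma,x)^{-1}\tilde v(p,\gamma x)$. Invariance of $\tilde v$ says that, for each $g\in G$, we have $V(gg_0,x)=V(g_0,x)$ for almost every $(g_0,x)$. By Fubini's theorem, $V(g_0,x)=v(x)$ almost everywhere for some section $v$. Taking $\gamma=1$ gives $\tilde v(p,x)=v(x)$ almost everywhere. Taking general $\gamma$ then gives $v(\gamma x)=w(\gamma,x)v(x)$.
\end{proof}

\subsection{Profinite actions}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By \eqref{eq:threshold}, there is $\kappa\in(1,Q/2)$ with $\lambda_1(\Gamma_i\backslash X)\geq\kappa(Q-\kappa)$ for all $i$. By Lemma~\ref{lem:decay}, the spaces $G/\Gamma_i$ have decay $(\kappa,C_0)$ with a common $C_0$. The $G$-space induced from $\oG$ is their inverse limit. The union of the spaces $L^2(G/\Gamma_i)$ is dense in its $L^2$-space, so it has the same decay. Take $F$ and $\eps$ from Proposition~\ref{prop:lattice}, with $\eta=1/5$.

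Let $w:\Gamma\times\oG\to\Delta$ be a cocycle. For $k\in\oG$, the formula $w^k(\gamma,x):=w(\gamma,xk)$ defines another cocycle. Translation is continuous in measure, so there is $i$ such that
\[
 m\{x:w^k(\gamma,x)\neq w(\gamma,x)\}\leq\eps\qquad(\gamma\in F,\ k\in\oG_i).
\]
Let $\Delta\times\Delta$ act on $Z=\Delta$ by $(a,a')z=az{a'}^{-1}$. Apply Proposition~\ref{prop:lattice} to the cocycle $(w^k,w)$ and the constant section $1$. For each $k\in\oG_i$ we obtain $\phi_k:\oG\to\Delta$ with
\begin{equation}\label{eq:phi}
 \phi_k(\gamma x)=w(\gamma,xk)\,\phi_k(x)\,w(\gamma,x)^{-1},\qquad m\{\phi_k\neq1\}\leq\tfrac15 .
\end{equation}

The set on which two solutions of the first equation agree is $\Gamma$-invariant. Since $\Gamma$ is dense in $\oG$, the action is ergodic, and this set is null or conull. In particular \eqref{eq:phi} determines $\phi_k$. The function $x\mapsto\phi_l(xk)\phi_k(x)$ solves the equation for $kl$ and equals $1$ on a set of measure at least $3/5$. Hence, for all $k,l\in\oG_i$,
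\begin{equation}\label{eq:phicocycle}
 \phi_{kl}(x)=\phi_l(xk)\,\phi_k(x)\qquad\text{almost everywhere}.
\end{equation}

The map $k\mapsto\phi_k$ takes values in the Polish space of measurable maps $\oG\to\Delta$, with the topology of convergence in measure. Its graph is defined by the closed conditions \eqref{eq:phi}, so the map is Borel \cite[Theorem~14.12]{Ke}. We may therefore take $\phi_k(x)$ jointly measurable in $(k,x)$.

For $x,x'$ in the same coset of $\oG_i$, put $f(x,x'):=\phi_{x^{-1}x'}(x)$. By \eqref{eq:phicocycle}, $f(x,x'')=f(x',x'')f(x,x')$ for almost every triple in a coset. In each of the finitely many cosets, choose $x_0$ so that this holds with $x=x_0$ for almost every $(x',x'')$, and put $\psi:=f(x_0,\cdot)$ on that coset. Then $\phi_k(x)=\psi(xk)\psi(x)^{-1}$ for almost every $(k,x)$.

Substituting in \eqref{eq:phi}, we see that the cocycle
\[
 w'(\gamma,x):=\psi(\gamma x)^{-1}w(\gamma,x)\psi(x)
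\]
satisfies $w'(\gamma,xk)=w'(\gamma,x)$ for almost every $(k,x)\in\oG_i\times\oG$. Thus it factors through $\Gamma\times\oG/\oG_i=\Gamma\times\Gamma/\Gamma_i$.
\end{proof}

\subsection{Complex hyperbolic lattices}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Here $Q=2n>2$. By Proposition~\ref{prop:gap}, every congruence subgroup $\Gamma'\leq\Gamma$ satisfies
\[
 \lambda_1(\Gamma'\backslash\HH^n_\CC)-(Q-1)\geq\frac65\Big(2n-\frac65\Big)-(2n-1)=\frac{10n-11}{25}>0 .
\]
Apply Theorem~\ref{thm:C}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cosys}]
The $G$-space induced from $\Gamma/\Gamma'$ is $G/\Gamma'$. By Proposition~\ref{prop:gap} and Lemma~\ref{lem:decay}, it has decay $(6/5,C_0)$ with $C_0$ independent of $\Gamma'$. Take $F$ and $\eps$ from Proposition~\ref{prop:lattice}, with $\eta=1/2$.

Let $\Delta$ act on itself by left multiplication, and let $u\equiv1$. An invariant section $v$ would give $w(\gamma,x)=v(\gamma x)v(x)^{-1}$, so there is none. Hence $d_u(\gamma)>\eps$ for some $\gamma\in F$. Let $\ell\geq1$ bound the word lengths of the elements of $F$. By \eqref{eq:defect} and the identity $d_u(s^{-1})=d_u(s)$, some $s\in S$ has $d_u(s)>\eps/\ell$. We may take $c=\eps/\ell$.
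\end{proof}

\subsection{Orbit equivalence and von Neumann algebras}

The deduction follows the usual pattern; compare \cite{Po1,Io1}.

\begin{proof}[Proof of Corollary~\ref{cor:W}]
For a free ergodic probability-preserving action of a non-elementary hyperbolic group, the crossed product has a unique Cartan subalgebra up to unitary conjugacy \cite{PV}; in our case this is also contained in \cite{OP}. By Singer's theorem \cite{Si}, an isomorphism of the crossed products therefore yields an orbit equivalence $\Theta:\oG\to Y$. Define a cocycle $w$ with values in $\Lambda$ by $\Theta(\gamma x)=w(\gamma,x)\Theta(x)$.

Theorem~\ref{thm:A} gives $i$, a homomorphism $\tau:\Gamma_i\to\Lambda$ and a map $\psi:\oG_i\to\Lambda$ with
\[
 w(\gamma,x)=\psi(\gamma x)\,\tau(\gamma)\,\psi(x)^{-1}\qquad(\gamma\in\Gamma_i,\ x\in\oG_i).
\]
The map $\Theta'(x):=\psi(x)^{-1}\Theta(x)$ on $\oG_i$ then satisfies $\Theta'(\gamma x)=\tau(\gamma)\Theta'(x)$. On each level set of $\psi$ it is injective and measure-preserving. The cardinality of its fibres thus has integral $m(\oG_i)$, and almost every fibre is finite.

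The $\Gamma$-orbits meet $\oG_i$ in $\Gamma_i$-orbits. So $\Theta'(x)$ and $\Theta'(x')$ lie in one $\Lambda$-orbit exactly when $x'\in\Gamma_ix$. Consider the finite sets
\[
 D(x):=\{\gamma\in\Gamma_i:\Theta'(\gamma x)=\Theta'(x)\}.
\]
They satisfy $D(\gamma x)=\gamma D(x)\gamma^{-1}$, so the law of $D(x)$ is a conjugation-invariant probability on a countable set. Each of its atoms has a finite orbit. Since $\Gamma_i$ is a torsion-free non-elementary hyperbolic group, its nontrivial conjugacy classes are infinite. Hence $D(x)=\{1\}$ almost everywhere.

It follows that $\tau$ is injective and that $\Theta'$ is a measure-preserving bijection onto a subset $Y_0\subseteq Y$. Put $\Lambda_0:=\tau(\Gamma_i)$. If $y$ and $\lambda y$ both belong to $Y_0$, then $\lambda y\in\Lambda_0y$, and freeness gives $\lambda\in\Lambda_0$. The translates $\lambda Y_0$, for $\lambda\in\Lambda/\Lambda_0$, are therefore disjoint, and they cover $Y$ by ergodicity. Comparing measures gives $[\Lambda:\Lambda_0]=[\Gamma:\Gamma_i]$.
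\end{proof}

\subsection{Real hyperbolic lattices}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose a point $o$ of the hyperboloid that lies on none of the hyperplanes $v^\perp$, $v\in\Gamma e$. Let $\chi$ be the function on $\Gamma e$ that equals $1$ when $\langle v,o\rangle>0$ and $0$ otherwise, and put $B(\gamma):=\gamma\chi-\chi$. The hyperplanes form a locally finite family, so $B(\gamma)$ has finite support. Moreover,
\[
 B(\gamma_1\gamma_2)=B(\gamma_1)+\gamma_1B(\gamma_2).
\]
The sum $I(\gamma):=\sum_vB(\gamma)(v)$ is the algebraic intersection number of the loop $\gamma$ with the hypersurface. As the latter is two-sided and nonseparating, $I:\Gamma\to\ZZ$ is a nonzero homomorphism.

The group $\Gamma$ preserves an $\mathcal O_F$-lattice containing $e$, and the congruence completion $\oG$ acts continuously on the profinite completion of this lattice. The orbit $\oG e$ contains the infinite set $\Gamma e$, so its invariant probability $\mu$ has no atoms. Choose clopen sets $U_j\subset\oG e$ with $0<\mu(U_j)\leq2^{-j}$, and define
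\[
 w_j(\gamma,x):=-\sum_{v\in\Gamma e}B(\gamma^{-1})(v)\,\ind_{U_j}(x^{-1}v).
\]
The identity for $B$ shows that $w_j:\Gamma\times\oG\to\ZZ$ is a cocycle. For each $\gamma$, the function $w_j(\gamma,\cdot)$ is bounded, and
\[
 \int w_j(\gamma,x)\,dm(x)=\mu(U_j)I(\gamma),\qquad m\{w_j(\gamma,\cdot)\neq0\}\leq2^{-j}\|B(\gamma^{-1})\|_1 .
\]

The first formula shows that $w_j$ is not a coboundary. Indeed, if $w_j(\gamma,x)=\psi(\gamma x)-\psi(x)$, then the Birkhoff averages of $w_j(\gamma,\cdot)$ under $\gamma$ tend to zero in measure. They are uniformly bounded, so the integral would vanish for every $\gamma$.

By the second formula and the Borel--Cantelli lemma, $w:=(w_j)_{j\geq1}$ is a cocycle with values in the countable group $\bigoplus_j\ZZ$. Since $\Gamma$ is finitely generated, a cocycle that factors through a finite level takes values in a finitely generated subgroup, and so involves only finitely many coordinates. If $w$ were cohomologous to such a cocycle, then $w_j$ would be a coboundary for all large $j$. This is a contradiction.
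\end{proof}

\appendix

\section{Geometric comparisons}\label{app:geom}

\begin{lemma}\label{lem:sphere}
Any two points of a sphere of radius $t$ in $X$ are joined, within the sphere, by a path of length at most $2\pi\sinh t$.
\end{lemma}

\begin{proof}
We use the standard description of $X$ as a hyperbolic space of dimension at least two over $\RR$, $\CC$, the quaternions or the octonions; see \cite[\S19]{Mo}. Each unit vector $v\in T_oX$ lies in a unique line $L$ over the relevant algebra. For all unit vectors $v'\in L$ and $z\perp L$, the real span of $v'$ and $z$ is tangent to a totally geodesic plane of curvature $-1$.

Given a second unit vector $v''$, choose $v'$ and $z$ as above so that $v''$ lies in their real span. The circle of radius $t$ in the plane of $v,z$ joins $\exp_o(tv)$ to $\exp_o(tz)$. The circle of radius $t$ in the plane of $v',z$ joins $\exp_o(tz)$ to $\exp_o(tv'')$. Each of the two arcs can be taken of length at most $\pi\sinh t$.
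\end{proof}

\begin{lemma}\label{lem:annulus}
There is $\delta>0$ such that $m_G(A_t\cup A_th)<\frac32m_G(A_t)$ for all $t\geq1$ and $h\in G_\delta$.
\end{lemma}

\begin{proof}
In polar coordinates, the radial density of $m_G$ at $r\geq1/2$ is comparable to $e^{Qr}$. Thus $m_G(A_t)$ is comparable to $e^{Qt}$. For $\delta\leq1/2$, the set $A_th\setminus A_t$ lies in the two shells $t-\delta\leq|g|\leq t$ and $t+1\leq|g|\leq t+1+\delta$. Their total measure is $O(\delta e^{Qt})$, with a constant depending only on $G$.
\end{proof}

\section{Spectral estimates}\label{app:spec}

Put $\rho:=Q/2$, and let $\varphi_s$ be the spherical function with Laplace eigenvalue $\rho^2-s^2$, where $s\in i\RR\cup[0,\rho]$. We use two standard facts \cite[Chapter~IV]{He}. First, $|\varphi_s|\leq\varphi_{s_0}$ whenever $0\leq\operatorname{Re}s\leq s_0\leq\rho$. Second, for $0<s\leq\rho$, the product $e^{(\rho-s)t}\varphi_s(a_t)$ has a finite positive limit as $t\to\infty$.

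\begin{lemma}\label{lem:decay}
Let $0<\kappa<\rho$. There is $C_0=C_0(G,\kappa)$ such that $G/\Gamma$ has decay $(\kappa,C_0)$ for every lattice $\Gamma$ with $\lambda_1(\Gamma\backslash X)\geq\kappa(Q-\kappa)$.
\end{lemma}

\begin{proof}
The operator $P_{\sigma_t}$ vanishes on the orthogonal complement of the $K$-invariant functions. These functions form $L^2(\Gamma\backslash X)$, on which $P_{\sigma_t}$ is the function of the Laplacian taking the value $\varphi_s(a_t)$ at $\rho^2-s^2$. On functions of mean zero, the hypothesis restricts the spectrum to $\operatorname{Re}s\leq\rho-\kappa$. The norm is therefore at most $\varphi_{\rho-\kappa}(a_t)\leq C_0e^{-\kappa t}$.
\end{proof}

The arithmetic input consists of the following two theorems. The first rests on Rogawski's classification \cite{Ro} and on the bounds of Luo--Rudnick--Sarnak \cite{LRS}. In our normalisation the $L^2$-spectrum of $\HH^2_\CC$ is $[4,\infty)$.

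\begin{theorem}[Bergeron--Clozel \cite{BC}]\label{thm:BC}
Let $\bH$ be a simply connected, almost $\QQ$-simple, $\QQ$-anisotropic group such that $\bH(\RR)$ is the product of $\SU(2,1)$ and a compact group. Then $\lambda_1(\Gamma'\backslash\HH^2_\CC)\geq84/25$ for every congruence subgroup $\Gamma'<\bH(\QQ)$.
\end{theorem}

\begin{theorem}[Burger--Sarnak \cite{BS}]\label{thm:BS}
Let $\bH<\bG$ be semisimple $\QQ$-groups. Suppose that a unitary representation of $\bG(\RR)$ occurs in $L^2$ of a congruence quotient of $\bG(\RR)$. Then its restriction to $\bH(\RR)$ is weakly contained in the direct sum of the $L^2$-spaces of the congruence quotients of $\bH(\RR)$.
\end{theorem}

We record the standard way of combining them.

\begin{proposition}\label{prop:gap}
Let $\bG$ be as in Theorem~\ref{thm:A}. For every congruence subgroup $\Gamma'<\bG(\QQ)$,
\[
 \lambda_1(\Gamma'\backslash\HH^n_\CC)\geq\frac65\Big(2n-\frac65\Big).
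\]
\end{proposition}

\begin{proof}
For $n=2$ this is Theorem~\ref{thm:BC}. Let $n\geq3$. Diagonalising the Hermitian form, we find a three-dimensional subspace of signature $(2,1)$ at the indefinite place. Its special unitary group gives an anisotropic $\QQ$-subgroup $\bH<\bG$. Choose $o$ and $(a_t)$ in the corresponding totally geodesic copy of $\HH^2_\CC$.

The quotient is compact, and $\frac65(2n-\frac65)\leq n^2$. So it suffices to consider an eigenvalue $n^2-s^2$ with $0<s<n$ and to prove that $n-s\geq6/5$. An eigenfunction generates a subrepresentation of $L^2(\Gamma'\backslash\bG(\RR))$, in which it has normalised matrix coefficient $\varphi_s$. This vector is fixed by a maximal compact subgroup of $\bH(\RR)$, including all the compact factors.

By Theorem~\ref{thm:BS}, the restriction of $\varphi_s$ to $\SU(2,1)$ is an average of spherical functions $\varphi^{\bH}_{s'}$ whose eigenvalues lie in the closure of the congruence spectra of $\bH$. By Theorem~\ref{thm:BC}, each such function is either constant or has $\operatorname{Re}s'\leq4/5$. The constant has weight zero, since $\varphi_s$ vanishes at infinity. Hence
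\[
 \varphi_s(a_t)\leq\varphi^{\bH}_{4/5}(a_t)=O(e^{-6t/5}).
\]
Since $\varphi_s(a_t)$ is asymptotic to a positive multiple of $e^{-(n-s)t}$, we obtain $n-s\geq6/5$.
\end{proof}

\end{document}
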